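# Nonlinear monodromy, point vortices and irreducibility

Claude

*Autonomous unpublished manuscript*

**Contents.** 1. Introduction. 2. The family of vortex systems. 3. Monodromy along a collision. 4. Parabolic elements. 5. Invariant geometric structures. 6. Irreducibility of the vortex equations. Appendix A. Appendix B.

## 1. Introduction

We study the equations of Helmholtz and Kirchhoff,

$$\dot z_i=\sum_{j\ne i}\frac{\Gamma_j}{w_i-w_j},\qquad \dot w_i=-\sum_{j\ne i}\frac{\Gamma_j}{z_i-z_j},\qquad 1\le i\le N, \tag{1.1}$$

where the circulations $\Gamma_i$ are nonzero real numbers. These equations govern $N$ point vortices in the plane: $z_i$ is the position of a vortex, $w_i=\bar z_i$, and physical time is $-2\pi\sqrt{-1}\,t$. We regard $z$, $w$ and $t$ as independent complex variables. Our aim is to prove that (1.1) is non-integrable and irreducible for every $N\ge4$ and every choice of circulations.

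### 1.1. The reduced system

Write $z_{ij}=z_i-z_j$, $w_{ij}=w_i-w_j$ and $\Gamma=\sum\Gamma_i$. The system is Hamiltonian for $\sum\Gamma_i\,dz_i\wedge dw_i$, with energy $H$, and it preserves a function $M$:

$$H=\sum_{i<j}\Gamma_i\Gamma_j\log(z_{ij}w_{ij}),\qquad M=\sum_{i<j}\Gamma_i\Gamma_j\,z_{ij}w_{ij}.$$

Fix $c\neq0$. Let $Y$ be the quotient of $\{M=c\}$ by the motions $(z,w)\mapsto(\lambda z+a,\lambda^{-1}w+b)$. It is a smooth variety of dimension $2N-4$, with a reduced symplectic form $\omega$. The equations induce a rational vector field $X=X_H$ on $Y$, which describes the evolution of the mutual distances. A scaling of $z$ and $t$ identifies all the values $c\ne0$.

### 1.2. First integrals

Three vortices are integrable, as Gröbli and Poincaré showed. For $N\ge4$ no further integral is expected, and numerical experiments support this [1]. The proofs known to us are perturbative and concern four vortices with circulations in special ranges. They are due to Ziglin [18], [11, appendix], Koiller and Carvalho [12], and Castilla, Moauro, Negrini and Oliva [7]; see [16] for a survey. To our knowledge the question has remained open for arbitrary circulations and arbitrary $N$, even for rational integrals. Its gravitational counterpart is treated in [14].

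**Theorem A.** *Let $N\ge4$, and let the $\Gamma_i$ be any nonzero real numbers. Every meromorphic first integral $I$ of $X$ on $Y$ satisfies $dI\wedge dH=0$.*

**Remark 1.1.** The condition $M\ne0$ holds for all real configurations when the circulations have the same sign, and for almost all of them otherwise. We do not treat the level $M=0$, which contains an integrable case [8]. Our integrals are meromorphic on the complex variety $Y$, collisions included. The perturbative works above concern real analytic integrals, so Theorem A does not subsume them.

### 1.3. Invariant geometric structures

An *algebraic distribution* is a germ of holomorphic subbundle of $TY$ defined by algebraic functions. Algebraic foliations and webs are examples.

Put $m=N-3$. Near a point $y$ where $X$ is regular and nonzero, the orbits in the energy level of $y$ form a symplectic manifold $O_y$ of dimension $2m$. Let $\mathcal R_k$ be the bundle whose fibre over $y$ consists of the $k$-jets of symplectic maps $(\mathbf C^{2m},0)\to(O_y,y)$. Since $X$, $\omega$ and $dH$ are rational, $\mathcal R_k$ is algebraic and $X$ lifts to a rational vector field on it.

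**Theorem B.** *Under the hypotheses of Theorem A:*

1. *the only $X$-invariant algebraic distributions containing $X$ are $\mathbf CX$, $\ker dH$ and $TY$;*
2. *for every $k$, every rational first integral $I$ of $X$ on $\mathcal R_k$ satisfies $dI\wedge dH=0$.*

In Malgrange's language [15, 2], the Galois groupoid is the full symplectic pseudogroup, inside the energy levels and transversally to the flow.

### 1.4. Irreducibility

Since $H$ is a logarithm, one should also look for transcendental integrals. The next statement covers elementary and Liouvillian functions, and solutions of flat linear systems with rational coefficients. We keep the hypotheses of Theorem A.

**Theorem C.** *Let $f$ be a germ of holomorphic first integral of $X$. If $f$ and all its partial derivatives generate a field of finite transcendence degree over $\mathbf C(Y)$, then $df\wedge dH=0$.*

Call a solution *generic* if its initial point is a generic point of $Y$ over $\mathbf Q(\Gamma_1,\dots,\Gamma_N)$, with $c$ normalized as in §2.1. Almost every real motion gives a generic solution. Recall that Kolchin's strongly normal extensions [13] include quadratures, the solution of linear equations of any order, and substitution in abelian functions.

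**Theorem D.** *Let $y(t)$ be a generic solution, and let $t=t(s)$ be any nonconstant holomorphic change of variable. Let $\mathbf C=K_0\subset\dots\subset K_l$ be fields of meromorphic functions of $s$, stable under $d/ds$. Suppose that each $K_{i+1}/K_i$ is strongly normal or has transcendence degree less than $2N-6$. Then the mutual distances are not all algebraic over $K_l$.*

The number $2N-6$ is the order left once the energy is fixed and time is eliminated. For $N=4$, Theorem D gives irreducibility in the sense of Painlevé, Nishioka and Umemura (see [6]).

### 1.5. Sources of the method

We follow the strategy of Cantat and Loray for Painlevé VI [3]. They deduce irreducibility from the absence of geometric structures invariant under the nonlinear monodromy. Their tool is a parabolic map, which fixes one fibre of a fibration pointwise and shears the nearby fibres. Our §4.1 adapts this argument, and §4.2 adapts their extension of a structure across curves to a fixed point.

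There is no Riemann–Hilbert correspondence for vortices. We compute the monodromy near a complex collision instead, by Poincaré–Melnikov integrals. The passage to leading terms goes back to Bruns and Ziglin; for Galois groupoids see [5]. Replacing a close pair by a single vortex is familiar from KAM theory [11]. Proposition 4.3 is a form of a case of Cartan's classification [10]. The passage from the groupoid to irreducibility is modelled on Casale's theorem in order two [4].

## 2. The family of vortex systems

### 2.1. Coordinates

Let $P=\sum\Gamma_iz_i$, $Q=\sum\Gamma_iw_i$ and $L=\sum\Gamma_iz_iw_i$, so that $M=\Gamma L-PQ$. Fix two indices $a,b$.

- If $\Gamma\ne0$, take $c=\Gamma$ and impose $w_a=0$, $w_b=1$, $P=0$, $L=1$.
- If $\Gamma=0$, take $c=-1$ and impose $w_a=0$, $z_b=0$, $P=Q=1$.

These equations give $z_a,w_a,z_b,w_b$ as polynomials in the other coordinates. We obtain a chart $\mathbf C^{2N-4}$ with $\omega=\sum_{i\ne a,b}\Gamma_i\,dz_i\wedge dw_i$. It is all of $Y$ if $\Gamma=0$, and it is $\{w_{ab}\ne0\}$ otherwise.

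The *shape* of a point is the class of $w$ modulo translations and dilations. The points of a given shape form an affine hyperplane $\{M(\cdot,w)=c\}$ in the space of $z$ modulo translations. This hyperplane misses the origin. Hence the $z_{ij}$ are pairwise nonproportional on it, and at most one of them is constant.

**Lemma 2.1.** *Let $N\ge4$, and let $\Phi$ be a nonconstant germ of function of the shape. Then $d(X\Phi)\wedge dH\ne0$.*

*Proof.* Fix a generic $w$ and put $\lambda_i=\Gamma_i^{-1}\partial\Phi/\partial w_i$. Then

$$X\Phi=-\sum_{i<j}\Gamma_i\Gamma_j\frac{\lambda_i-\lambda_j}{z_{ij}} .$$

Invariance of $\Phi$ gives $\sum\Gamma_i\lambda_i=\sum\Gamma_i\lambda_iw_i=0$. If $\lambda_i$ depended only on the sign of $\Gamma_i$, these two equations would force $\lambda=0$. So $\lambda_i\ne\lambda_j$ for some pair with $\Gamma_i\Gamma_j>0$.

On the fibre of $w$, the function $z_{ij}$ is nonconstant and $X\Phi$ has a simple pole along $z_{ij}=0$. Write $dH=\Gamma_i\Gamma_j\,dz_{ij}/z_{ij}+\beta$ on this fibre. The restriction of $\beta$ to $z_{ij}=0$ is the logarithmic form of $N-1\ge3$ vortices with nonzero circulations, so it is nonzero. Thus $d(X\Phi)\wedge dH$ has a double pole. ∎

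### 2.2. Three vortices

In this subsection $N=3$, so $Y$ is a surface. A *closed orbit* of a Hamiltonian is a loop in a regular level curve. Its *period* is the integral of the complex time along the loop.

**Lemma 2.2.** *For every real $\nu\ne0$, the Hamiltonian $F=e^{\nu H}$ has a family of closed orbits with nonconstant period.*

*Proof.* Take a pair $i,j$ with $\Gamma_*=\Gamma_i+\Gamma_j\ne0$ and centre of vorticity $(z_*,w_*)$. Let $k$ be the third index, $\gamma=\Gamma_i\Gamma_j$ and $\mu=\gamma/\Gamma_*$. Set

$$x=\frac{z_{ij}}{z_*-z_k},\quad x'=\frac{w_{ij}}{w_*-w_k},\quad s=z_{ij}w_{ij},\quad S=(z_*-z_k)(w_*-w_k).$$

Then $s=xx'S$, $c=\Gamma\mu s+\Gamma_*\Gamma_kS$ and $\omega=\mu\,x^{-1}dx\wedge ds$. Moreover

$$H=\gamma\log s+\Gamma_*\Gamma_k\log S+f(x)+f(x'),\qquad f(x)=O(x^2).$$

Let $\zeta$ be the constant multiple of $e^{H/\gamma}$ that is equivalent to $s$ at $x=x'=0$. On the loop $|x|=|\zeta|^{1/2}$ of a small level of $\zeta$,

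$$s=\zeta\Big(1+\frac{\Gamma\Gamma_k}{c}\zeta-\frac{f(x)+f(x')}{\gamma}+O(|\zeta|^2)\Big),$$

and $x'$ is a constant multiple of $\zeta x^{-1}(1+O(\zeta))$. The action of this loop is therefore

$$A=\mu\oint s\,\frac{dx}x=2\pi\sqrt{-1}\,\mu\Big(\zeta+\frac{\Gamma\Gamma_k}{c}\zeta^2+O(\zeta^3)\Big).$$

The period is $\pm dA/dF$, and $F$ is a constant multiple of $\zeta^{\nu\gamma}$. So the period can be constant only if $\nu\gamma=1$ and $\Gamma=0$. When $\Gamma=0$, all three pairs are allowed and their products $\gamma$ are not all equal. We then choose one with $\nu\gamma\ne1$. ∎

**Lemma 2.3.** *The function $H$ has a nondegenerate critical point on $Y$, away from the collisions.*

*Proof.* Let $\gamma_k=\Gamma_i\Gamma_j$ and $\zeta_k=z_{ij}$, for $(i,j,k)$ in cyclic order.

Suppose $\sum\gamma_k\ne0$. Near an equilateral triangle use the squared sides $s_k$, so that $M=\sum\gamma_ks_k$ and $H=\sum\gamma_k\log s_k$. The point $s_1=s_2=s_3$ of $\{M=c\}$ is critical. Its Hessian is a nonzero multiple of $\sum\gamma_k\,ds_k^2$, restricted to the orthogonal of the nonisotropic vector $(1,1,1)$. It is nondegenerate.

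Suppose $\sum\gamma_k=0$. Then $B=\sum\gamma_k\log\zeta_k$ is defined on the projective line $\{\sum\zeta_k=0\}$. We have $Y=\mathbf P^1\times\mathbf P^1\setminus\{M=0\}$ and $H=B(z)+B(w)$. The form $dB$ has three simple poles, hence exactly one zero, which is simple. It is $\zeta_k=\gamma_k$. At the corresponding critical point, $M=\sum\gamma_k^3=3\gamma_1\gamma_2\gamma_3\ne0$. ∎

**Lemma 2.4.** *Let $\Phi$ be a nonconstant germ of function of the shape that continues analytically outside finitely many shapes. Then $X^j\Phi\ne0$ for all $j\ge1$.*

*Proof.* Let $v=w_{13}/w_{12}$. By §2.1, $H$ is nonconstant on every fibre of $v$ outside the collisions. So $Xv$ vanishes identically on none of these fibres, and $X\Phi\ne0$.

The curve $\{Xv=0\}$ has a branch $D$ through the critical point of Lemma 2.3, and $D$ is not a fibre. At a general point of $D$, the field $X$ is nonzero and tangent to the fibre, hence transverse to $D$. The function $X\Phi$ vanishes on $D$. If it were a first integral it would vanish identically. Thus $X^2\Phi\ne0$.

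Suppose finally that $\Phi$ is a polynomial of degree $j\ge2$ in time along general orbits. Continue it around a closed orbit of Lemma 2.2, of period $T\ne0$. The difference $\Phi(t+T)-\Phi(t)$ is a function of the shape of the same kind, and has degree $j-1$. Repeating this, we reach degree $1$, which has been excluded. ∎

## 3. Monodromy along a collision

From now on $N\ge4$.

### 3.1. Expansion near the divisor $z_1=z_2$

Choose a pair, numbered $\{1,2\}$, with $\Gamma_0=\Gamma_1+\Gamma_2\ne0$, and a chart with $a,b\ge3$. Let $(z_0,w_0)$ be the centre of vorticity of the pair, and put

$$\varepsilon=z_{12},\qquad u=w_{12},\qquad\gamma=\Gamma_1\Gamma_2,\qquad\mu=\gamma/\Gamma_0 .$$

Let $(Y',\omega',H',X')$ be the reduced system with circulations $\Gamma_0,\Gamma_3,\dots,\Gamma_N$, in the corresponding chart. Our chart is $Y'\times\mathbf C^2$, with coordinates $(y,\varepsilon,u)$, and $\omega=\omega'+\mu\,d\varepsilon\wedge du$. Substitution gives

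$$H=\gamma\log(\varepsilon u)+H'(y)-\gamma\log\varphi+O(\varepsilon),$$

$$\varphi=\prod_{k\ge3}\Big(1+\frac{\Gamma_2u}{\Gamma_0w_{0k}}\Big)^{-\Gamma_k/\Gamma_2}\Big(1-\frac{\Gamma_1u}{\Gamma_0w_{0k}}\Big)^{-\Gamma_k/\Gamma_1}. \tag{3.1}$$

The remainder is a power series in $\varepsilon$ with rational coefficients. Set $\eta=e^{H/\gamma}$, $F=e^{-H'/\gamma}$ and $g=F\varphi/u$. Solving for $\varepsilon$, we get

$$\varepsilon=\eta g+\sum_{j\ge2}c_j\,(\eta g)^j, \tag{3.2}$$

where the $c_j$ and the form $d\log g$ are rational in $(y,u)$. On a level of $\eta$, with $u$ as time, the orbits satisfy

$$dy/du=\mu X_\varepsilon, \tag{3.3}$$

where $X_\varepsilon$ is the Hamiltonian field on $Y'$ of the right side of (3.2).

### 3.2. Euler integrals

For $\eta=0$ the orbits are the lines $y=\text{const}$. Take a loop $\ell$ in such a line, based at a general point $u_0$, along which $g$ returns to its initial value. By (3.3), its holonomy on the transversal $\{u=u_0\}$ is

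$$(\eta,y)\mapsto\big(\eta,\;y+\mu\eta X_{F\Phi}(y)+O(\eta^2)\big),\qquad \Phi=\oint_\ell\varphi\,\frac{du}u .$$

The Euler integral $\Phi$ is a function of the shape of $y$. It continues analytically as long as the singular points of the integrand remain distinct. A small loop around $u=0$ gives a nonzero constant.

**Proposition 3.1.** *There is a chart $Y'\times\mathbf C^2$ satisfying (3.2) and (3.3), and there are two loops with holonomy*

$$h(\eta,y)=\big(\eta,\;y+\eta^dX_f(y)+O(\eta^{d+1})\big),\qquad d\ge1, \tag{3.4}$$

*where $f$ is a nonzero constant multiple of a function $F$ for the first loop, and of a function $G$ for the second.*

*If $N\ge5$, then $Y'$ is as in §3.1, $F=e^{-H'/\gamma}$, and $d(X_FG)\wedge dF\ne0$.*

*If $N=4$, then $Y'$ is a surface and:*

- **(P1)** *$F$ has a family of closed orbits with nonconstant period;*
- **(P2)** *$X_F^jG\ne0$ for all $j\ge1$;*
- **(P3)** *$F$ has a nondegenerate critical point $p$. Near general points of each branch of the level of $F$ through $p$, every determination of $G$ is holomorphic, and it is nonconstant on that branch.*

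*Proof.* The circulations proportional to a permutation of $(1,-1,1,-1)$ are treated in Appendix B. In all other cases, Appendix A provides a pair and a loop for which $\Phi$ is nonconstant. Put $G=F\Phi$. Since $X_F=-\gamma^{-1}FX'$, we have $X_F^jG=(-\gamma)^{-j}F^{j+1}X'^j\Phi$.

For $N\ge5$, apply Lemma 2.1. For $N=4$, apply Lemmas 2.2, 2.3 and 2.4. For (P3), note also that the shape is nonconstant on every level curve of $F$. ∎

### 3.3. Leading terms

Let $R_k(Y')$ be the bundle of $k$-jets of symplectic maps $(\mathbf C^{2m},0)\to Y'$. Hamiltonian fields lift to it, and we denote the lifts by the same letters. The set $\{u=u_0,\ \eta=\text{const}\}$ is a graph over $Y'$ on which $\omega=\omega'$. So over the transversal, $\mathcal R_k$ is the pull-back of $R_k(Y')$.

**Lemma 3.2.**

1. *Let $I$ be a meromorphic first integral on $Y$, or a rational first integral on $\mathcal R_k$, with $dI\wedge dH\ne0$. Then $X_F$ and $X_G$ annihilate a nonconstant function $J=g^jR$ that is independent of $u$. Here $j\in\mathbf Z$, and $R$ is meromorphic on $Y'\times\mathbf C_u$, respectively rational on $R_k(Y')\times\mathbf C_u$.*
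2. *Suppose that Theorem B(1) fails. Then either $X_F$ and $X_G$ preserve a common algebraic distribution other than $0$ and $TY'$, or there is an algebraic vector field $Z$ on $Y'$ such that*

$$[X_F,Z]=d\,X_F,\qquad[X_G,Z]=d'X_G,\qquad d,d'\ge1. \tag{3.5}$$

*Proof.* (1) Expand $I$ in powers of $\varepsilon$ and substitute (3.2). The coefficient of $\eta^j$ has the form $g^jR$. Since $dI\wedge dH\ne0$, there is a first nonconstant coefficient $J$. Equation (3.3) gives $\partial_uJ=0$, and (3.4) gives

$$0=I\circ h-I=\eta^{j+d}X_fJ+O(\eta^{j+d+1}).$$

(2) Let $\mathcal D$ be a counterexample. Near a general point of $\varepsilon=0$, the quotient $\mathcal D/\mathbf CX$ has a Puiseux expansion in $\varepsilon$ with algebraic coefficients. It has finitely many determinations. After replacing each loop by a power, which multiplies $f$ by a positive integer, we may assume that $h$ preserves a given determination.

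If $\mathcal D\subset\ker dH$, it defines a family of distributions on $Y'$ depending on $\eta$. Their limit at $\eta=0$ is algebraic and has the same rank. The term of order $\eta^d$ in the invariance equation says that $X_f$ preserves this limit.

Otherwise, by the first case applied to $\mathcal D\cap\ker dH$, we may assume that $\mathcal D/\mathbf CX$ is a line. On the transversal it is spanned by a unique field $W=\eta\partial_\eta+Z(\eta,y)$ with $Z$ tangent to $Y'$. Uniqueness gives $h^*W=W$, and the leading part of this equation is

$$\eta^d\big([X_f,Z]-dX_f\big)=0.$$

If $Z$ has a pole at $\eta=0$, its leading coefficient commutes with $X_F$ and $X_G$ and spans an algebraic line field. If not, $Z(0,\cdot)$ is algebraic and satisfies (3.5). ∎

These identities between germs persist under analytic continuation.

## 4. Parabolic elements

Let $J$ be a function on $R_k(Y')$ such that $d\log J$ is rational and $X_FJ=X_GJ=0$. The condition $X_fJ=0$ is a system of linear partial differential equations in $f$, with rational coefficients. Its formal solutions at a point $p$ form a Lie algebra $\mathcal L_p$ under the Poisson bracket. The flows of $X_F$ and $X_G$ preserve this system.

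### 4.1. Twists

**Lemma 4.1.** *If $N=4$, then $X_F$ and $X_G$ preserve no common algebraic line field. Moreover, for any $J$ as above, $\mathcal L_p$ has infinite dimension for $p$ in a nonempty open set.*

*Proof.* Let $T(F)$ be the period in (P1). Take a general point $p$ on one of these closed orbits, and put $T_0=T(F(p))$. The flow of $X_F$ for time $T_0$ along the orbit defines a germ $\theta$ fixing $p$. In coordinates $(\tau,F)$ with $X_F=\partial_\tau$,

$$\theta(\tau,F)=(\tau+T_0-T(F),\,F).$$

This map is parabolic. It fixes one level curve pointwise, and its differential at $p$ is a nontrivial transvection.

A power of $\theta$ preserves each determination of an $X_F$-invariant algebraic line field. The line field must therefore be $\mathbf CX_F$. If $X_G$ preserved it, $X_FG$ would be a function of $F$, contrary to (P2).

The operator $\theta^*$ preserves $\mathcal L_p$ and is unipotent on each jet space. So its logarithm $(T_0-T(F))X_F$ preserves $\mathcal L_p$ too. Hence $\mathcal L_p$ contains all the series $(T_0-T(F))^jX_F^jG$. They are nonzero by (P2), and their orders of vanishing tend to infinity. ∎

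### 4.2. A fixed point

**Lemma 4.2.** *If $N=4$, no algebraic vector field satisfies (3.5).*

*Proof.* Let $p$ be the critical point in (P3), and let $D$ be an irreducible germ of curve through $p$. Either $F$ or $G$ is nonconstant on $D$. So one of $X_F$, $X_G$ is transverse to $D$ at general points. Write it as $\partial_\tau$ in a flow box.

By (3.5), the components of $Z$ are affine in $\tau$. Thus every determination of $Z$ extends holomorphically across $D$ there. It follows that no curve of poles or of branching passes through $p$, and $Z$ is holomorphic at $p$.

The flow of $Z$ multiplies $X_F$ by constants $e^{\pm ds}$. It therefore fixes the isolated zero $p$, and the eigenvalues of $X_F$ at $p$ must vanish. This contradicts nondegeneracy. ∎

### 4.3. Transvections

We use one standard fact on linear systems with rational coefficients, a consequence of the formal existence theorem of Riquier and Janet (see [17]). *At a very general point, a nonzero homogeneous polynomial of degree $j$ is the leading form of a formal solution if and only if it is annihilated by the principal symbols of all operators of order $j$ in the left ideal generated by the system.*

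The fibre $\Xi_p\subset T_p^*Y'$ of the characteristic variety thus consists of $0$ and the covectors all of whose positive powers are leading forms of elements of $\mathcal L_p$. If $\Xi_p=0$, the system has finite type. In that case it is equivalent to a rational flat connection, and $\mathcal L_p$ has finite dimension.

**Proposition 4.3.** *Suppose that $X_F$ and $X_G$ preserve no common algebraic distribution other than $0$ and $TY'$, and that the system is not of finite type. Then $J$ is constant.*

*Proof.* Let $\xi,\xi'\in\Xi_p$ with $\{\xi',\xi\}\ne0$. The derivation $\{\xi'^2,\cdot\}$ preserves the space of leading forms of each degree. Its exponentials are transvections, so $\xi+\mathbf C\xi'\subset\Xi_p$.

Let $\Xi'$ be an irreducible component of $\Xi_p$. It varies algebraically with $p$, and the local flows of $X_F$ and $X_G$ preserve it. By hypothesis it spans $T_p^*Y'$. Two general elements of $\Xi'$ are therefore not orthogonal, and their span lies in $\Xi_p$. The closure of $\Xi'+\Xi'$ is irreducible, contains $\Xi'$ and lies in $\Xi_p$, so it equals $\Xi'$. Hence $\Xi'$ is linear, and $\Xi_p=T_p^*Y'$.

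Powers of linear forms span the homogeneous polynomials, so every formal function belongs to $\mathcal L_p$. Hamiltonian fields span the tangent spaces of $R_k(Y')$, whence $dJ=0$. ∎

## 5. Invariant geometric structures

We argue by induction on $N$. In §6, Theorem C is deduced from Theorem B for the same value of $N$. So for $N\ge5$ we may use Theorems A, B and C on $Y'$.

### 5.1. Proof of Theorem A

Suppose $dI\wedge dH\ne0$, and let $J=g^jR$ be given by Lemma 3.2. If $N=4$, then $X_F$ and $X_G$ are generically independent by (P2). So $J$ is constant, a contradiction.

Let $N\ge5$. The function $J/F^j=\varphi^jR/u^j$ is independent of $u$, and $\varphi=1$ at $u=0$. So it is the restriction of $R/u^j$ to $u=0$, a single-valued meromorphic function on the chart of $Y'$.

As a leading coefficient in $\eta$, the function $J$ does not depend on the choice of $a,b\ge3$. These charts cover the reduced space of $N-1$ vortices outside $\{w_3=\dots=w_N\}$, which has codimension at least $2$. By Levi's extension theorem, $J/F^j$ is a meromorphic first integral of $X'$ on that whole space.

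By induction $dJ\wedge dF=0$. Since $J$ is nonconstant and $X_GJ=0$, we get $X_FG=0$. This contradicts Proposition 3.1. ∎

### 5.2. Proof of Theorem B; step 1

We exclude both alternatives of Lemma 3.2(2). For $N=4$ this is done by Lemmas 4.1 and 4.2. Let $N\ge5$, so that $\dim Y'=2m\ge4$.

**Lemma 5.1.** *The only $X_F$-invariant algebraic distributions are $0$, $\mathbf CX_F$, $\ker dF$ and $TY'$.*

*Proof.* If $\mathcal D$ is invariant, so is its symplectic orthogonal $\mathcal D^\perp$. If one of them contains $X_F$, apply Theorem B(1) on $Y'$.

Otherwise neither lies in $\ker dF$. Theorem B(1) then gives $\mathcal D+\mathbf CX_F=\mathcal D^\perp+\mathbf CX_F=TY'$. Both distributions have rank $2m-1$, which is impossible because their ranks add up to $2m$. ∎

Since $d(X_FG)\wedge dF\ne0$, the field $X_G$ preserves neither $\mathbf CX_F$ nor $\ker dF$. This excludes the first alternative.

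Suppose that $Z$ satisfies (3.5). Then $X_F$ and $Z$ span an $X_F$-invariant algebraic distribution of rank at most $2$. By Lemma 5.1, $Z=\tau X_F$ for some function $\tau$, and (3.5) gives $X_F\tau=d$. The product $\tau F$ is algebraic, so $d\log\tau$ is algebraic. Thus $\ker d\tau$ is an invariant algebraic hyperplane field that does not contain $X_F$, contrary to Lemma 5.1. This proves Theorem B(1).

### 5.3. Proof of Theorem B; step 2

Suppose that (2) fails, and let $J$ be given by Lemma 3.2(1). By step 1 and Proposition 4.3, the system $X_fJ=0$ has finite type. For $N=4$ this contradicts Lemma 4.1.

Let $N\ge5$, and let $\Theta=(f_1,\dots,f_r)$ be a basis of local solutions. The $f_i$ and their derivatives generate a field of finite transcendence degree over $\mathbf C(Y')$. The kernel of $d\Theta$ is a rational $X_F$-invariant distribution. It does not contain $X_F$, because $X_FG\ne0$. By Lemma 5.1, $\Theta$ is generically an immersion.

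The solutions form a Lie algebra containing $F$. So $X_F\Theta=A\Theta$ for a constant matrix $A\ne0$. We define a function $\tau$ with $X_F\tau=1$ as follows.

- If $A$ has an eigenvalue $\lambda\ne0$, take a solution $f\neq0$ with $X_Ff=\lambda f$ and put $\tau=\lambda^{-1}\log f$.
- If $A$ is nilpotent, take a solution with $X_Ff\ne0=X_F^2f$ and put $\tau=f/X_Ff$.

The components of $e^{-\tau A}\Theta$ are first integrals of $X'$, and they satisfy the hypothesis of Theorem C. Together with $\tau$ they give an immersion, so $2m-1\ge3$ of them are independent. This contradicts Theorem C on $Y'$. ∎

## 6. Irreducibility of the vortex equations

### 6.1. Generic solutions

Fix a generic solution $y(t)$. The flow identifies the spaces $O_{y(t)}$ with one another. A formal submanifold $V$ of this common space defines, for each $k$, a curve $t\mapsto j^k_{y(t)}V$ in the algebraic bundle of $k$-jets of submanifolds of the spaces $O_y$. Say that $V$ is *bounded* if the dimensions of the Zariski closures of these curves are bounded independently of $k$.

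**Lemma 6.1.** *A bounded formal submanifold has dimension $0$ or $2m$.*

*Proof.* Let $k_0=\mathbf Q(\Gamma_1,\dots,\Gamma_N)$. Lift the solution to $\mathcal R_k$, starting from a frame that is generic over $k_0$. This embeds $k_0(\mathcal R_k)$ as a differential field into the meromorphic germs in $t$.

By the Wronskian criterion, this field is linearly disjoint from $\mathbf C$ over its own constants. So the codimension of the Zariski closure of the lift equals the transcendence degree of those constants. By Theorem B(2), the closure is either $\mathcal R_k$ or, locally, an energy level. In both cases it contains the whole fibre over $y(0)$.

The closure of the curve $j^kV$ therefore contains the orbit of $j^k_{y(0)}V$ under the symplectic germs fixing the base point. Suppose $0<\dim V<2m$. Choose a coordinate $q$ vanishing on $V$, and a linear form $\xi$ that is nonzero on the tangent space of $V$ and satisfies $\{\xi,q\}(0)\ne0$. The function $\{\xi^j,q\}$ has order exactly $j-1$ on $V$. So the Hamiltonians $\xi^j$, for $2\le j\le k+1$, move $j^kV$ in independent directions. The orbit has dimension at least $k$, and $V$ is not bounded. ∎

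### 6.2. Proof of Theorem C

Suppose $df\wedge dH\ne0$, and start a generic solution at a point where this form does not vanish. The level of $f$ defines a hypersurface $V$ in the orbit space. Its jets are rational in $y(t)$ and in the derivatives of $f$ at $y(t)$. Restriction to a curve cannot increase the transcendence degree, so $V$ is bounded. This contradicts Lemma 6.1. ∎

### 6.3. Proof of Theorem D

Write $\partial=d/ds$ and $y=y(t(s))$. For a differential field $K\supset\mathbf C$, let $V_K$ be the Zariski closure of $y$ over $K$, and let $T_K$ be its tangent space at $y$. Let $\rho(K)$ be the dimension of the image of $T_K\cap\ker dH$ in $\ker dH/\mathbf CX$. The proof of Lemma 6.1 gives $\rho(\mathbf C)=2m$.

**Lemma 6.2.** *Either $\rho(K)=2m$, or else $T_K\cap\ker dH=0$ and $K(y)$ is stable under $\partial$.*

*Proof.* Let $\mathfrak p$ be the ideal of $V_K$ in a chart. For $q\in\mathfrak p$,

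$$q^\partial(y)+t'(s)\,(Xq)(y)=0,$$

where $q^\partial$ is obtained by differentiating the coefficients. If $X\in T_K$, then $\mathfrak p$ is stable under $q\mapsto q^\partial$. It is then defined over $\mathbf C$, and $\rho(K)=2m$.

Otherwise $t'(s)=W(y)$ for a rational function $W$ with coefficients in $K$. So $K(y)$ is stable under $\partial$, and $\partial+WX$ preserves $\mathfrak p$ in the local ring at $y$.

Specialize finitely many generators of $\mathfrak p$ at values of $s$ near a general point. They define submanifolds $V_s$ through $y(s)$, which the flow of $\partial_s+WX$ carries to one another. Each $V_s$ is contained in the energy level or transverse to it, and $X$ is not tangent to it. Its intersection with the level therefore projects to a submanifold of the orbit space, of dimension $\rho(K)$ and independent of $s$.

The jets of this submanifold are rational in $y$ and in the coefficients of the generators, so it is bounded. Lemma 6.1 concludes. ∎

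Suppose now that the mutual distances are algebraic over $K_l$. Then so is $y$, and $\rho(K_l)=0$. By Lemma 6.2, some step $K\subset K'$ of the tower has $\rho(K)=2m$ and $\rho(K')=0$. The codimension of $T_{K'}$ in $T_K$ is at most the transcendence degree of $K'/K$. This degree is thus at least $2m=2N-6$, so $K'/K$ is strongly normal.

Such an extension is finitely generated, and $\operatorname{Der}(K'/K)$ has a basis of derivations commuting with $\partial$, given by the Lie algebra of its Galois group [13, Ch. VI]. Put

$$\mathfrak D=\{\xi\in\operatorname{Der}(K'(y)/K):\ dH(\xi y)=0\}.$$

Since $dH$ is closed and $dH(\partial y)=0$, the space $\mathfrak D$ is stable under $[\partial,\cdot]$. By Lemma 6.2, restriction embeds it in the trivial differential module $K'(y)\otimes\operatorname{Der}(K'/K)$. A submodule of a trivial module is trivial, so $\mathfrak D$ is spanned by derivations commuting with $\partial$. As $\rho(K)>0$, one of them, $\xi$, has $\xi y$ not proportional to $X$.

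Consider the formal curve $y_\sigma=\exp(\sigma\xi)\,y$. It lies in the energy level, and $\partial y_\sigma$ is proportional to $X(y_\sigma)$. So it projects to a smooth formal curve in the orbit space, independent of $s$.

Choose generators of $K'(y)/K$, including the coordinates of $y$, and write their images under $\xi$ as rational functions of them. The generators and the coefficients of these expressions generate a $\xi$-stable field that is finitely generated over $\mathbf C$. It contains all the $\xi^jy$. Our formal curve is therefore bounded, contrary to Lemma 6.1. ∎

## Appendix A

We show that some pair gives a nonconstant integral $\Phi$, unless the circulations are proportional to a permutation of $(1,-1,1,-1)$.

For a pair $\{i,j\}$ with nonzero sum, each other index $k$ contributes two distinct singular points to (3.1), with exponents $-\Gamma_k/\Gamma_i$ and $-\Gamma_k/\Gamma_j$. Take points $u_k$, $u_l$ belonging to distinct indices, with exponents $\alpha$, $\beta$. We can let $\delta=u_l-u_k$ tend to $0$ while the other singular points stay away from $u_k$. Each of the following conditions gives a nonconstant $\Phi$.

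- **(a)** $\alpha=-1$. The residue at $u_k$ is a nonconstant product of powers of linear forms.
- **(b)** $\alpha$ is a negative integer and $\beta\notin\mathbf Z$. The residue at $u_k$ is asymptotic to a nonzero multiple of $\delta^{\alpha+\beta+1}$.
- **(c)** $\alpha,\beta>-1$ are not integers, and $\alpha+\beta\ne-1$. Take the commutator of loops around $u_k$ and $u_l$. Its integral is a nonzero multiple of $\int_{u_k}^{u_l}\varphi\,du/u$. By Euler's beta integral, this is asymptotic to a nonzero multiple of $\delta^{\alpha+\beta+1}$.

**I.** Suppose $\Gamma_i=\Gamma_k$ with $i\ne k$. If some third index $j$ has $\Gamma_j\ne-\Gamma_i$, the pair $\{i,j\}$ satisfies (a). Otherwise the remaining $N-2$ circulations all equal $-\Gamma_i$. If $N\ge5$, two of these form a pair satisfying (a). If $N=4$, we are in the excluded case.

In the two remaining cases the circulations are distinct, and we order them by decreasing absolute value.

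**II.** Suppose $|\Gamma_1|>|\Gamma_2|$. Take the pair $\{1,2\}$, with $k=3$, $\alpha=-\Gamma_3/\Gamma_1$ and $l=4$. Then $0<|\alpha|<1$, and the two exponents of $l$ are distinct and lie in $(-1,1)\setminus\{0\}$. One of them satisfies (c).

**III.** Suppose $\Gamma_1=-\Gamma_2$, and let $x=|\Gamma_1/\Gamma_3|>1$. Take the pair $\{j,3\}$, where $\{j,k\}=\{1,2\}$, and $l=4$. Then $\alpha=-\Gamma_k/\Gamma_3$ is $x$ or $-x$, according to the choice of $j$. The exponent $\beta=-\Gamma_4/\Gamma_j$ lies in $(-1,1)\setminus\{0\}$. If $x$ is an integer, choose $\alpha=-x$ and use (b). Otherwise choose $\alpha=x$ and use (c). ∎

## Appendix B

We prove Proposition 3.1 for the circulations $(1,-1,1,-1)$, that is, for two equal dipoles (compare [9]). After scaling, take $P=Q=2$. Put

$$z_{12}=1+s,\quad w_{12}=1+r,\quad x=\tfrac12(z_1+z_2-z_3-z_4),\quad u=\tfrac12(w_1+w_2-w_3-w_4),$$

and let $a(x)=1/(1-x^2)$. Then

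$$\omega=ds\wedge du+dx\wedge dr,\qquad e^H=\big(a(s)-a(x)\big)\big(a(r)-a(u)\big).$$

Take for $Y'$ the $(x,r)$-plane, and set $\varepsilon=1+s$, $\eta=e^{-H}$ and $b=a(r)-a(u)$. Solving $1-s^2=\eta b/(1+\eta\,a(x)b)$ gives

$$\varepsilon=\tfrac12\eta b-\tfrac12\eta^2b^2\big(a(x)-\tfrac14\big)+O(\eta^3),$$

and every coefficient is even in $u$. So (3.2) and (3.3) hold with $g=b/2$ and $\mu=1$.

The symplectic substitution $x\mapsto x+\frac12\eta u\,a'(r)$ removes the first-order term of (3.3). It tends to the identity as $\eta\to0$, so it does not change the leading term of any holonomy map. The new Hamiltonian is

$$-\tfrac12\eta^2b^2\big(a(x)-\tfrac14\big)-\tfrac14\eta^3\,ub^2\,a'(x)a'(r)+\eta^3(\text{even in }u)+O(\eta^4).$$

The residue of $b^2$ at $u=1$ is $a(r)-\frac14$. On a large circle, even functions have zero integral, and the coefficient of $1/u$ in $ub^2$ is $2a(r)$. A small loop around $u=1$ and a large circle therefore give (3.4), with $d=2$ and $d=3$ respectively, and with

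$$F=\big(a(x)-\tfrac14\big)\big(a(r)-\tfrac14\big),\qquad G=a'(x)\,a(r)\,a'(r).$$

On the real square $|x|,|r|<1$, the function $F$ is proper. Its only critical point there is a nondegenerate minimum at the origin. The area enclosed by a level curve increases and stays below $4$ as $F\to\infty$. So its derivative, which is the period, is not constant. This is (P1).

If $X_F^jG=0$, then $G$ is both polynomial and periodic in time on these curves, hence constant on each of them. But $G$ is odd in $x$ and not identically zero. This proves (P2).

Finally, the branches of the critical level are tangent to $x=\pm\sqrt{-1}\,r$, and $G=4xr+\cdots$ at the origin. This proves (P3). ∎
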